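\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Theorem \ref{thmmain}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand\thepart{\Alph{part}}

\newcommand{\B}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Cob}{\mathsf{Cob}}
\newcommand{\Bord}{\mathsf{Bord}}
\newcommand{\Vect}{\mathsf{Vect}}
\newcommand{\Fun}{\mathsf{Fun}}
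\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\FP}{\mathrm{FPdim}}
\newcommand{\ot}{\otimes}

\begin{document}

\begin{center}
\textbf{\large The Reconstruction of Modular Categories\\ from Non-Compact Topological Field Theories}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
A not necessarily semisimple modular category gives rise to a non-compact three-dimensional topological field theory. We prove a converse for theories that are defined only on closed surfaces and bordisms between them. Suppose that the connected sum product on the state spaces has no zero divisors and that some separating 2-handle acts by a non-zero map. Then the theory embeds into the Kerler-Lyubashenko theory of a finite ribbon category that is modular up to one possible transparent fermion. The image contains all conformal blocks that factor through a projective object. We assume no finiteness, semisimplicity or unitarity, and no extension to the circle. In particular, the state spaces are finite-dimensional, and the invariants of closed three-manifolds are Lyubashenko invariants.
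\end{abstract}

\tableofcontents

\section{Introduction and summary}

The spaces of conformal blocks of a finite ribbon category can be multiplied. If $\mathbb{F}=\int^{X}X^\vee\ot X$ is the canonical coend of such a category $\Cc$, the space in genus $n$ is $\Cc(I,\mathbb{F}^{\ot n})$, and the monoidal product turns the sum of these spaces into a graded algebra. Woike \cite[Section~11]{Woi} derives this multiplication from the modular microcosm principle and identifies it with the connected sum. He proves that the product maps are injective \cite[Proposition~11.6]{Woi}. He also shows that the product can distinguish theories that the mapping class group representations for closed surfaces cannot \cite[Corollary~11.4]{Woi}.

This suggests reversing the construction. Suppose that we are given only vector spaces for closed surfaces, with their connected sum product and an action of three-dimensional bordisms. \emph{Must there be a modular category behind them?} For theories that already assign a linear category to the circle and are defined on all bordisms, this is answered in \cite{BDSV}, and the resulting categories are semisimple. The categories relevant to logarithmic conformal field theory are not semisimple. They produce \emph{non-compact} theories \cite{DGGPR,CGPV}, which are defined only on those bordisms in which each component meets the outgoing boundary. In this article, we treat non-compact theories for which no value on the circle is given.

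We work over an algebraically closed field $k$ of characteristic zero. Let $Z$ be a non-compact theory, possibly with framing anomaly, and let $Z_n$ be its value on the closed surface of genus $n$. A 1-handle joining two surfaces and the 2-handle separating them again give us maps
\[
\star:Z_m\ot Z_n\longrightarrow Z_{m+n}\ ,\qquad \nabla:Z_{m+n}\longrightarrow Z_m\ot Z_n\ .
\]
We call $Z$ \emph{regular} if
\begin{itemize}
\item[(R1)] $a\star b\neq 0$ for all non-zero $a\in Z_m$ and $b\in Z_n$, and
\item[(R2)] at least one of the maps $\nabla$ is non-zero.
\end{itemize}
The theories coming from modular categories are regular (Example~\ref{exconverse}). For them, (R1) is a consequence of the injectivity mentioned above.

An object is \emph{transparent} if its double braiding with every object is the identity. We say that a finite ribbon category is \emph{modular up to sign} in each of the following two cases:
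\begin{itemize}
\item It is modular, i.e.\ all transparent objects are sums of copies of $I$.
\item The transparent objects form a copy of super vector spaces with trivial twist, and the odd line does not lie in the tensor subcategory generated by $\mathbb{F}$.
\end{itemize}
The \emph{reduced coend} is the quotient of $\mathbb{F}$ by the radical of its Hopf pairing, as in \cite{Lyu}. In the modular case, it is $\mathbb{F}$ itself \cite{Shi}. Finally, let $\Cob$ be the category of connected cobordisms between surfaces with one boundary component. The punctured torus $H$ is a Hopf algebra in $\Cob$.

\begin{mainthm}[Reconstruction]
Let $Z$ be a regular non-compact theory. Then there are
\begin{itemize}
\item a finite ribbon category $\Cc$ that is modular up to sign, with reduced coend $L$,
\item a braided monoidal functor $J:\Cob\to\Cc$ that sends $H$, with its Hopf structure, pairing and ribbon form, to $L$, with its canonical Hopf structure, pairing and ribbon form,
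\item and injective linear maps $Z_n\to\Cc(I,L^{\ot n})$.
\end{itemize}
These maps intertwine $\star$ with $\ot$, and the action of each cobordism $N$ with composition with $J(N)$. Their images contain all morphisms that factor through a projective object.
\end{mainthm}

The stated properties characterize $J$ as the Kerler-Lyubashenko functor \cite{KL,Ker}, up to the usual normalization of the integral and the anomaly. They also determine $Z$ on all remaining bordisms (Remark~\ref{remdetermined}). Thus two non-vanishing conditions force a theory on closed surfaces to come from a finite tensor category. In particular, its state spaces are finite-dimensional, its Dehn twists are quasi-unipotent up to scalars, and its three-manifold invariants are those of Lyubashenko (Corollary~\ref{corconsequences}).

Neither (R1) nor (R2) can be omitted (Remark~\ref{remhypotheses}). We do not assert that the embedding is surjective beyond the semisimple case. The tensor subcategory generated by $L$ is constructed canonically, but $\Cc$ is a graded extension of it that involves choices, and we make no uniqueness claim for $\Cc$.

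\paragraph{Earlier work.}
Juh\'asz \cite{Juh} describes the theories defined on all bordisms as J-algebras, i.e.\ graded algebras with a coproduct and compatible mapping class group actions. This translates the axioms into algebra, but does not produce a category. The Hopf algebra $H$ is due to Crane-Yetter and Kerler \cite{CY,Ker}, and \cite{BP} gives a presentation of $\Cob$ in terms of it. The constructions in \cite{Lyu,KL,DGGPR,CGPV}, as well as the recent ones in \cite{And,MW,Yer}, build theories from given input, which is the direction opposite to ours.

Our proof uses several ideas from elsewhere. The comparison of $n!$ with exponential growth in Lemma~\ref{lemmasplit} is adapted from Etingof-Penneys \cite{EP}. The construction of an abelian category from splitting objects follows Benson-Etingof-Ostrik \cite{BEO} and Coulembier \cite{Cou}. The functional in Lemma~\ref{lemmatrace} is a modified trace in the sense of \cite{GKP}. Part~B relies on the extension theory of \cite{ENO,DN13,DN21}. The main new point is that the coproduct $\nabla$ produces projective objects and a modified trace, and that these, together with $H$, force finiteness.

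\paragraph{Structure of the article.}
The article has two parts:
\begin{itemize}
\item[(A)] We construct from $Z$ a finite ribbon category $\B$ that contains the image $L$ of $H$. In general, $\B$ is not modular and $L$ is larger than its coend, because closed surfaces only see the adjoint subcategory of $\Cc$.
\item[(B)] We recover the missing objects from the category of $L$-comodules and prove the main result.
\end{itemize}

\part{From closed surfaces to a finite ribbon category}

\section{Reminder on cobordisms and the punctured torus}

Let $\Bord$ be the extended bordism category \cite[Chapter~IV]{Tur}. Its objects are closed oriented surfaces with a Lagrangian subspace of their first real homology. Its morphisms are oriented bordisms with an integer weight, and composition corrects the weights by a Maslov index. The subcategory $\Bord^{\mathrm{nc}}$ consists of the bordisms all of whose components meet the outgoing boundary. A \emph{non-compact theory} is a symmetric monoidal functor $Z:\Bord^{\mathrm{nc}}\to\Vect$ to vector spaces of arbitrary dimension. A change of weight acts by a non-zero scalar. Oriented theories are a special case.

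The category $\Cob$ has as objects the standard surfaces $H^{\ot n}$ of genus $n\geq0$ with one boundary circle. Its morphisms are connected weighted cobordisms whose vertical boundary is a cylinder. It is a ribbon category under boundary connected sum, with unit $I$ the disk, braiding $c$ and twist $\theta$. Closing the vertical boundary with $\mathbb{D}^2\times[0,1]$ defines a functor $\Cob\to\Bord^{\mathrm{nc}}$, through which $\Cob$ acts on the spaces $Z_n$.

We need the following standard facts, see \cite{KL,Ker,Hab,BP}. Our conventions are those in which $H$ corresponds to the coend.

\medskip\noindent\textbf{(H1)}
The object $H$ is a Hopf algebra, with product $\mu$ and counit $e$. It has a non-degenerate Hopf pairing $\omega:H\ot H\to I$, an integral $\lambda:H\to I$, and a convolution invertible \emph{ribbon form} $v:H\to I$ that is invariant under the antipode. These structure morphisms, together with the copairing, the inverses of $v$ and of the antipode, and the change of weight, generate $\Cob$ as a braided monoidal category.

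For right $H$-comodules $Y,Y'$ with coactions $\delta_Y,\delta_{Y'}$, we put
\[
W_{Y,Y'}=(\id_{Y\ot Y'}\ot\omega)(\id_Y\ot c_{H,Y'}\ot\id_H)(\delta_Y\ot\delta_{Y'})\ ,\qquad
T_Y=(\id_Y\ot v)\delta_Y\ .
\]

\noindent\textbf{(H2)}
Drilling a tunnel parallel to the boundary defines a coaction $\delta_Y:Y\to Y\ot H$ on every object of $\Cob$. It is natural in $Y$. It is also monoidal, i.e.\ $\delta_{Y\ot Y'}$ is the tensor product coaction. For these coactions,
\[
W_{Y,Y'}=c_{Y',Y}c_{Y,Y'}\ ,\qquad T_Y=\theta_Y\ .
\]
Moreover, $\Omega_Y:=(\id_Y\ot\lambda)\delta_Y$ is the cylinder on $Y$, surgered along a boundary parallel curve with its surface framing. We choose the weight of $\lambda$ such that $\Omega_Y$ has weight zero.

\medskip\noindent\textbf{(H3)}
A morphism $H^{\ot m}\to H^{\ot n}$ built from the Hopf structure, $c$, $\omega$, $v$ and $\delta$ is represented by a tangle of $m$ arcs in a handlebody of genus $n$. This is the same tangle that defines the corresponding morphism for the coend of a ribbon category. Isotopic tangles represent the same cobordism.

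Let us explain how (H3) proves identities that are natural in comodules. Every comodule embeds into a cofree one, so it suffices to treat the comodules $b\ot H$. In the tangle picture, such a comodule looks like $x\ot y$, where $y$ is the last strand, $x$ collects all other strands, and $H$ coacts on $y$ only. A tensor product $(x\ot y)\ot(x'\ot y')$ is brought to this form by passing $y$ over $x'$. Then $W$ is the double braiding of $y$ and $y'$, while $T$ is the twist of $y$. For example, this gives us
\begin{align}
T_{Y\ot Y'}&=W_{Y,Y'}(T_Y\ot T_{Y'})\ ,\label{eqntwist}\\
W_{Y,Y'\ot Y''}&=(W_{Y,Y'}c_{Y,Y'}^{-1}\ot\id)(\id\ot W_{Y,Y''})(c_{Y,Y'}\ot\id)\label{eqnWmult}
\end{align}
for comodules over the image of $H$ under any braided monoidal functor.

\section{The ribbon category of a non-compact theory}

\begin{lemma}\label{lemmaD}
For any non-compact theory $Z$, there is an additive, idempotent complete, $k$-linear ribbon category $\D$ and a ribbon functor $\Cob\to\D$, $H\mapsto L$, with the following properties:
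\begin{itemize}
\item[(i)] Every object is a summand of a finite sum of tensor powers of $L$.
\item[(ii)] $\D(I,L^{\ot n})=Z_n$, compatibly with the action of $\Cob$, and $\ot$ corresponds to $\star$.
\item[(iii)] $\delta$ extends to a natural monoidal coaction on $\D$.
\end{itemize}
\end{lemma}

\begin{proof}
Enlarge $\Cob$ by allowing a connected cobordism to have an additional closed incoming boundary $\Sigma$, labeled by a vector in $Z(\Sigma)$. The structure morphisms of $\Cob$ make this a ribbon category. Indeed, the naturality of $c$ and $\theta$ only involves a collar of the vertical boundary. The same applies to $\delta$. Let $\D'$ be the linear span of this category.

A labeled cobordism $I\to H^{\ot n}$ has a value in $Z_n$: We close the vertical boundary, fill the incoming sphere with a ball, and apply $Z$ to the label. This defines a linear map $\D'(I,H^{\ot n})\to Z_n$. It is surjective, as one sees by labeling the cylinder on the closed surface. Composition with a labeled cobordism acts on values through a bordism in $\Bord^{\mathrm{nc}}$. Therefore, the kernels form a subfunctor of $\D'(I,-)$.

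In a ribbon category, such a subfunctor defines a tensor ideal via $\D'(Y,Y')\cong\D'(I,Y'\ot Y^\vee)$. Let $\D$ be the additive idempotent completion of the quotient by this ideal. The tensor product of two cobordisms out of $I$ closes up to their boundary connected sum, which proves the statement about $\star$.
\end{proof}

\begin{lemma}[Cutting property]\label{lemmacut}
For each $Y\in\D$, there is an element $\nabla_Y=\sum_ia_i\ot b_i\in\D(I,Y)\ot_k\D(Y,I)$ with the following properties:
\begin{itemize}
\item[(i)] If $f:Y\to Y'$ and $\nabla_{Y'}=\sum_ja_j'\ot b_j'$, then $\sum_ifa_i\ot b_i=\sum_ja'_j\ot b'_jf$.
\item[(ii)] $\Omega_Y=\sum_ia_ib_i$.
\item[(iii)] If (R2) holds, then $\nabla_Y\neq0$ for some $Y$.
\end{itemize}
\end{lemma}

\begin{proof}
The coproduct is a map $\nabla:\D(I,Y\ot Y')\to\D(I,Y)\ot_k\D(I,Y')$ for tensor powers $Y,Y'$ of $L$. We claim that it is natural in both variables. For labeled cobordisms $f$ and $g$, the closure of $f\ot g$ is the union of $f$ and $g$ along their vertical cylinder. Attach the 2-handle at the top of this cylinder. The cylinder and the core of the handle then form a disk, and cutting along it leaves the closures of $f$ and $g$. Hence, we have obtained the boundary connected sum of these closures along their incoming surfaces. We get the same bordism if we first attach the 2-handle and then the two closures. This proves the claim.

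As a consequence, $\nabla$ extends to all objects of $\D$. Define $\nabla_Y$ as the image of the coevaluation $I\to Y\ot Y^\vee$. Then (i) is naturality. The composite $\star\circ\nabla$ is surgery along the connected sum curve, so it equals composition with $\Omega_Y\ot\id$. This is (ii). Finally, every morphism $I\to Y\ot Y'$ arises from the coevaluation by a morphism $Y^\vee\to Y'$, which gives us (iii).
\end{proof}

\section{Projective objects from the coproduct}

From now on, $Z$ is regular. By rigidity, (R1) says that $f\ot g\neq0$ for all non-zero morphisms $f,g$ of $\D$.

Write $\nabla_Y=\sum_ia_i\ot b_i$ with linearly independent $a_i$ and linearly independent $b_i$. Let $M(Y)\subset\D(I,Y)$ and $M'(Y)\subset\D(Y,I)$ be their spans. These finite-dimensional spaces are dual to each other via $\langle b_i,a_j\rangle=\delta_{ij}$. By Lemma~\ref{lemmacut}~(i), they form subfunctors of $\D(I,-)$ and $\D(-,I)$, and
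\begin{equation}\label{eqnadjoint}
\langle b,fa\rangle=\langle bf,a\rangle\qquad\text{for } a\in M(Y),\ f:Y\to Y',\ b\in M'(Y')\ .
\end{equation}
Let $\mathcal{J}(Y,Y')=M(Y'\ot Y^\vee)$ be the tensor ideal corresponding to $M$. Let $\Pp\subset\D$ be the full subcategory of objects whose identity lies in $\mathcal{J}$. It is closed under sums, summands, duals and tensor products with arbitrary objects.

\begin{proposition}\label{propproj}
The morphism spaces of $\D$ are finite-dimensional, and $\D(I,I)=k$. Moreover:
\begin{itemize}
\item[(i)] There is an object $X\in\Pp$ with $\D(I,X)=k\iota$ and $\D(X,I)=k\varepsilon$, where $\langle\varepsilon,\iota\rangle=1$.
\item[(ii)] Let $P\in\Pp$. For every non-zero $x:I\to V$, each morphism $I\to P$ factors through $x$, and $x\ot\id_P$ is a split monomorphism. For every non-zero $y:V\to I$, the morphism $y\ot\id_P$ is a split epimorphism.
\item[(iii)] For $P\in\Pp$, we have $M(P)=\D(I,P)$ and $M'(P)=\D(P,I)$.
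\end{itemize}
\end{proposition}

\begin{proof}
Choose $0\neq a\in M(Y)$ for some $Y$. By (R1), the map $x\mapsto a\ot x=(\id\ot x)a$ embeds $\D(I,V)$ into $M(Y\ot V)$. Hence, all morphism spaces are finite-dimensional, and the domain $\D(I,I)$ equals $k$. In particular, $\D$ is a Krull-Schmidt category.

Let $x:I\to V$ be non-zero, and let $Y$ be arbitrary. Precomposition with $x$ is the map $M(\id_Y\ot x^\vee):\mathcal{J}(V,Y)\to M(Y)$. By \eqref{eqnadjoint}, its transpose is $b\mapsto b\ot x^\vee$, which is injective by (R1). Therefore,
\begin{equation}\label{eqnsimple}
M(Y)=\mathcal{J}(V,Y)\circ x\ .
\end{equation}
Take an indecomposable $X$ with $0\neq\iota\in M(X)$. By \eqref{eqnsimple}, some $j\in\mathcal{J}(X,X)$ satisfies $j\iota=\iota$. It is not nilpotent and hence invertible, so $X\in\Pp$. Choose $\varepsilon\in M'(X)$ with $\langle\varepsilon,\iota\rangle=1$.

For $P\in\Pp$, we have $\D(I,P)=M(P)$ because $\mathcal{J}$ is an ideal. The factorization in (ii) is now \eqref{eqnsimple}. Applied to the coevaluation $I\to P\ot P^\vee$, it yields a left inverse of $x\ot\id_P$. The statement on $y$ follows by duality.

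If $s$ is a section of $\varepsilon\ot\id_P$, then any $b:P\to I$ equals $\varepsilon(\id_X\ot b)s$, so it lies in $M'(P)$. This proves (iii). Finally, \eqref{eqnsimple} shows that $M(X)$ is a simple module over the local algebra $\D(X,X)$. It is therefore one-dimensional, which proves (i).
\end{proof}

Write $\ev_Y:Y^\vee\ot Y\to I$ and $\coev_Y:I\to Y^\vee\ot Y$ for the duality morphisms. For an endomorphism $f$ of $P\in\Pp$, we define
\[
t_P(f)=\langle\ev_P(\id\ot f),\coev_P\rangle\ .
\]
We denote by $\tr_Y$ the partial trace over a left tensor factor $Y$.

\begin{lemma}\label{lemmatrace}
Let $P,Q\in\Pp$ and $Y\in\D$.
\begin{itemize}
\item[(i)] $t_P(hg)=t_Q(gh)$, and this defines a perfect pairing between $\D(P,Q)$ and $\D(Q,P)$.
\item[(ii)] $t_{Y\ot P}(f)=t_P(\tr_Yf)$.
\item[(iii)] $t_P(\Omega_P)=\dim\D(I,P)$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eqnadjoint}, both sides in (i) equal the pairing of the mate $P^\vee\ot Q\to I$ of $h$ with the mate $I\to P^\vee\ot Q$ of $g$. This pairing is perfect by Proposition~\ref{propproj}~(iii). For (ii), apply \eqref{eqnadjoint} to $\coev_{Y\ot P}=(\id\ot\coev_Y\ot\id)\coev_P$. For $a:I\to P$ and $b:P\to I$, we have
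\[
t_P(ab)=\langle b(a^\vee\ot\id_P),\coev_P\rangle=\langle b,a\rangle\ .
\]
Now (iii) follows from Lemma~\ref{lemmacut}~(ii).
\end{proof}

\section{Finiteness}

Let $i_Y:Y^\vee\ot Y\to L$ be the mate of $\delta_Y$.

\begin{lemma}\label{lemmagrowth}
For each $Y\in\D$, the dimension of $\D(Y^{\ot n},Y^{\ot n})$ grows at most exponentially in $n$.
\end{lemma}

\begin{proof}
For $P\in\Pp$, write $\coev_P=h_P\iota$ using Proposition~\ref{propproj}~(ii), and put $\xi_P=i_Ph_P\in\D(X,L)$. Since $\delta$ is monoidal, $i_{P\ot Q}$ is the composite of $\mu(i_P\ot i_Q)$ with a braiding, and this braiding carries $\coev_{P\ot Q}$ to $\coev_P\ot\coev_Q$. Lemma~\ref{lemmatrace}~(iii) and \eqref{eqnadjoint} give us
\[
\dim\D(I,P\ot Q)=\langle\lambda i_{P\ot Q},\coev_{P\ot Q}\rangle=\langle\lambda\mu(\xi_P\ot\xi_Q),\iota\ot\iota\rangle\ .
\]
The right hand side is a fixed bilinear form on the finite-dimensional space $\D(X,L)$, evaluated on $\xi_P$ and $\xi_Q$.

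Put $V=Y\ot Y^\vee$ and $d_n=\dim\D(I,X\ot X\ot V^{\ot n})$. Taking $P=X\ot V^{\ot m}$ and $Q=X\ot V^{\ot n}$, we find that the Hankel matrix $(d_{m+n})$ has finite rank over $k$, and hence over $\mathbb{Q}$. Thus $(d_n)$ satisfies a linear recurrence and grows at most exponentially. By (R1), $d_n$ is an upper bound for $\dim\D(I,V^{\ot n})=\dim\D(Y^{\ot n},Y^{\ot n})$.
\end{proof}

A morphism $F$ is \emph{split} if $FGF=F$ for some $G$.

\begin{lemma}\label{lemmasplit}
For each $f:Y\to Y'$ in $\D$, the morphism $F=f\ot\id_X$ is split.
\end{lemma}

\begin{proof}
Suppose that $F$ does not lie in the subspace of morphisms of the form $FGF$. By Lemma~\ref{lemmatrace}~(i), there is some $h:Y'\ot X\to Y\ot X$ with $t(hF)\neq0$ and $t(hFGF)=0$ for all $G$. By Lemma~\ref{lemmatrace}~(i) and (ii), this means
\[
FhF=0\qquad\text{and}\qquad u:=\tr_Y(hF)\neq0\ .
\]
Let $h_n:Y'^{\ot n}\ot X^{\ot n}\to Y^{\ot n}\ot X^{\ot n}$ be obtained from $h^{\ot n}$ by moving all $X$-strands to the right, underneath the other strands. Consider the linear map
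\[
\tau:\D(Y^{\ot n},Y^{\ot n})\longrightarrow\D(X^{\ot n},X^{\ot n})\ ,\qquad g\longmapsto\tr_{Y^{\ot n}}\big(h_n(f^{\ot n}g\ot\id)\big)\ .
\]
Then $\tau(\id)=u^{\ot n}$, which is non-zero by (R1).

Now let $g$ be a braid with non-trivial underlying permutation. In the diagram for $\tau(g)$, some strand runs from the output of one copy of $h$ to the input of a different copy. This strand carries one coupon $f$, which we slide back to the first copy. That copy now has $f$ on both its input and its output. Hence, $\tau(g)=0$.

Choose a braid $g_\pi$ for each permutation $\pi$ of $n$ letters. Then $\tau(g_\pi g_{\pi'}^{-1})$ is non-zero exactly if $\pi=\pi'$. Therefore, the $n!$ endomorphisms $g_\pi$ of $Y^{\ot n}$ are linearly independent. This contradicts Lemma~\ref{lemmagrowth}.
\end{proof}

\begin{theorem}\label{thmfinite}
There is a finite ribbon category $\B$ and a faithful linear ribbon functor $\D\to\B$ that identifies $\Pp$ with the projective objects of $\B$. The functor is bijective on morphisms whose source or target lies in $\Pp$. The coaction $\delta$ extends to a natural monoidal coaction of $L$ on $\B$ that satisfies the equations in (H2).
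\end{theorem}

\begin{proof}
\emph{The monoidal category.} Let $\widehat{\Pp}$ be the abelian category of linear functors $\Pp^{\mathrm{op}}\to\Vect$. Day convolution gives it a braided tensor product that preserves colimits. We send $Y\in\D$ to the functor $\D(-,Y)$ and denote the latter again by $Y$. For $Q\in\Pp$, we have $(F\ot Q)(P)=F(P\ot Q^\vee)$. Therefore, $-\ot X$ is exact. It is also faithful, since $P$ is a summand of $P\ot X^\vee$.

The same formula shows that $I$ is a unit. It also shows that the lax monoidal structure of $\D\to\widehat{\Pp}$ becomes invertible after tensoring with $X$, so that it is invertible. The functor is faithful because $x\varepsilon=x\ot\varepsilon\neq0$ for each non-zero $x:I\to V$. The statement on morphisms out of $\Pp$ is the Yoneda lemma, and the one on morphisms into $\Pp$ follows by duality.

\emph{Exactness and rigidity.} Let $\B\subset\widehat{\Pp}$ consist of the objects $F$ with $F\ot X\in\Pp$. It contains the image of $\D$, and it is closed under $\ot$ because $X$ is a summand of $X\ot X$. If $\varphi$ is a morphism in $\B$, then $\varphi\ot\id_X\ot\id_X$ is split by Lemma~\ref{lemmasplit}, and so is its retract $\varphi\ot\id_X$. Hence, $\B$ is closed under kernels and cokernels, and short exact sequences in $\B$ split after tensoring with $X$. As $-\ot X$ is exact and faithful, the tensor product of $\B$ is exact in each variable.

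The morphisms $\id\ot\varepsilon:F\ot X\to F$ are epimorphisms. So each object of $\B$ is the cokernel of a morphism in $\Pp$, and $\Pp$ is the subcategory of projectives. For an exact tensor product, cokernels of morphisms between dualizable objects are dualizable, see \cite[Section~2]{BEO}. Thus $\B$ is rigid. Its morphism spaces are finite-dimensional, and $\B(I,I)\subset\D(X,I)$ is one-dimensional, so $I$ is simple. The twist and the coaction extend from $\Pp$ by right exactness.

\emph{Finiteness.} It remains to show that $\Pp$ has finitely many indecomposable objects up to isomorphism. For such an object $P$, let $S_P\in\widehat{\Pp}$ be its simple quotient. By Lemma~\ref{lemmatrace}~(i), we have $\D(-,P)\cong\D(P,-)^*$ on $\Pp$, and this functor contains $S_P$. Hence, $S_P$ is the image of an endomorphism of $P$ and lies in $\B$.

Put $S=S_P^\vee$ and $\chi_P=i_S\,\coev_S\in\B(I,L)$. For an indecomposable $Q\in\Pp$, monoidality of $\delta$ gives us
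\begin{equation}\label{eqnorthogonality}
(\id_Q\ot\lambda\mu)(c_{L,Q}\ot\id_L)(\chi_P\ot\delta_Q)=\tr_S(\Omega_{S\ot Q})\ .
\end{equation}
We compute the right hand side with Lemma~\ref{lemmacut}~(ii). The space $\D(S\ot Q,I)\cong\B(Q,S_P)$ vanishes for $Q\not\cong P$, so then the result is zero. For $Q=P$, this space is one-dimensional. The result is then a composite of non-zero morphisms $P\to S_P\to P$, which is non-zero.

The left hand side of \eqref{eqnorthogonality} is linear in $\chi_P$. Therefore, the $\chi_P$ are linearly independent in $\B(I,L)\subset\D(X,L)$, and there are only finitely many of them.
\end{proof}

\begin{lemma}\label{lemmatrivial}
If the coaction $\delta_b$ on $b\in\B$ is trivial, then $b$ is a sum of copies of $I$.
\end{lemma}

\begin{proof}
We have $\Omega_{b\ot X}=\id_b\ot\Omega_X=\id_b\ot\iota\varepsilon$, and this morphism has image $b$. By Lemma~\ref{lemmacut}~(ii), it factors through a sum of copies of $I$.
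\end{proof}

\part{The reconstruction of the modular category}

\section{Comodules as a graded extension}

Let $\E$ be the finite tensor category of right $L$-comodules in $\B$, with forgetful functor $F:\E\to\B$. Each $b\in\B$ gives us two comodules, namely $b^0$ with the trivial coaction and $b^\delta$ with the coaction $\delta_b$. For $Y\in\E$ and $b\in\B$, put
\[
\sigma_{Y,b}=c_{b,Y}^{-1}W_{Y,b^\delta}:Y\ot b\longrightarrow b\ot Y\ ,\qquad
\alpha_Y=(e\ot\id_Y)W_{L,Y}:L\ot Y\longrightarrow Y\ ,
\]
where $L$ is the regular comodule. We denote the Drinfeld center by $\Zc(\B)$.

\begin{lemma}\label{lemmacomod}
\begin{itemize}
\item[(i)] The morphisms $\sigma$ define a braiding on $\E$ and a braided tensor functor $\Phi:\E\to\Zc(\B)$ that lifts $F$.
\item[(ii)] The assignment $Y\mapsto(Y,\alpha_Y)$ is an equivalence from $\E$ to the category of left $L$-modules in $\B$, and
\[
\alpha_{b^\delta\ot Y}=(\id_b\ot\alpha_Y)(\sigma_{L,b}\ot\id_Y)\ ,\qquad\alpha_{Y\ot b^0}=\alpha_Y\ot\id_b\ .
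\]
\end{itemize}
\end{lemma}

\begin{proof}
Every object of $\B$ is a quotient of a sum of tensor powers of $L$, so we can use (H3) and write $Y=x\ot y$.

In the tangle for $\sigma_{Y,b}$, the strand $y$ passes over $b$, and $x$ passes under $b$. This is a half braiding that is multiplicative in $Y$. If $b$ underlies a comodule $x'\ot y'$, we bring source and target to the standard form described after (H3). Then $\sigma$ becomes $c_{x',x}^{-1}\ot c_{y,y'}$, which is colinear because the crossing of $y$ and $y'$ slides through the handle. This proves (i).

In the tangle for $\alpha_Y$, the arc representing $L$ passes over $x$ and encircles $y$. Associativity and the two formulas in (ii) are isotopies in which all strands with trivial coaction stay at the bottom. By non-degeneracy of $\omega$, the passage from coactions to actions is bijective.
\end{proof}

We have $\sigma_{a^0,b}=c_{b,a}^{-1}$ and $\sigma_{a^\delta,b}=c_{a,b}$. This gives us a braided tensor functor
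\[
\Psi:\B^\rev\boxtimes\B\longrightarrow\E\ ,\qquad a\boxtimes b\longmapsto a^0\ot b^\delta\ ,
\]
where $\B^\rev$ carries the inverse braiding. As in \cite{EGNO}, a tensor functor is \emph{surjective} if each object of its target is a subquotient of an object in its image.

\begin{lemma}\label{lemmaPsi}
The functor $\Psi$ is an equivalence onto a tensor subcategory $\E_0\subset\E$, and $\Phi$ is surjective.
\end{lemma}

\begin{proof}
The image of a comodule map $a^0\to b^\delta$ is a subobject of $b$ on which $\delta$ is trivial. By Lemma~\ref{lemmatrivial}, we obtain $\E(a^0,b^\delta)=\B(a,I)\ot_k\B(I,b)$. By duality, $\Psi$ is fully faithful on objects of the form $a\boxtimes b$, and in particular on projectives.

Let $\E_0$ consist of the subquotients of objects in the image of $\Psi$. A surjective tensor functor preserves projectives \cite[Theorem~6.1.16]{EGNO}. Since projectives are injective, each projective of $\E_0$ is a summand of the image of a projective. Therefore, $\Psi$ is an equivalence onto $\E_0$.

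Let $\mathbb{F}_\B$ be the coend of $\B$. The coaction $\delta$ defines a Hopf algebra map $i:\mathbb{F}_\B\to L$. Recall that right $\mathbb{F}_\B$-comodules form the category $\B\boxtimes\B$, while right $\mathbb{F}_\B$-modules form $\Zc(\B)$, see \cite{Shi}. The functor $\Psi$ is corestriction along $i$. By the first part, $i$ identifies $\mathbb{F}_\B$ with the largest subcomodule of $L$ that lies in $\E_0$, so $i$ is injective.

If we identify $\E$ with right $L$-modules through $\omega$, then $\Phi$ is restriction along $i$. Each $\mathbb{F}_\B$-module is a quotient of some $b\ot\mathbb{F}_\B\subset b\ot L$. Hence, $\Phi$ is surjective.
\end{proof}

\begin{proposition}\label{propgrading}
There is a faithful grading $\E=\bigoplus_{u\in U}\E_u$ by a finite abelian group, with neutral component $\E_0\simeq\B^\rev\boxtimes\B$. As an $\E_0$-module category, each $\E_u$ is the Deligne product of an invertible $\B^\rev$-module category and an invertible $\B$-module category.
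\end{proposition}

\begin{proof}
\emph{The group.} Let $\Phi^r$ be the right adjoint of $\Phi$, and put $R=\Phi^r(I)$. Since $\Phi$ is surjective, $\Zc(\B)$ is the category of modules over the commutative algebra $R$ in $\E$. Because $\Phi$ is braided, the isomorphisms $R\ot Y\cong\Phi^r\Phi Y\cong Y\ot R$ are compatible with both the braiding and its inverse. So $R$ is transparent.

The transparent objects of $\E$ are sent to transparent objects of $\Zc(\B)$, i.e.\ to sums of copies of $I$. They therefore form a Tannakian category $\mathsf{Rep}(U)$, where $U$ is a finite group, and $R$ is the algebra of functions on $U$. In other words, $\Zc(\B)$ is the de-equivariantization of $\E$. Thus $U$ acts on $\Zc(\B)$ by braided autoequivalences, and $\E$ is the equivariantization \cite[Section~4]{DGNO}. In particular,
\begin{equation}\label{eqndim}
\FP(\E)=|U|\,\FP(\B)^2=|U|\,\FP(\E_0)\ .
\end{equation}

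\emph{The grading.} Let $A\in\Zc(\B)$ be the value on $I$ of the right adjoint of the forgetful functor. The right adjoint of $F$ sends $I$ to the regular comodule $L$, with algebra structure $\mu$. Hence, $L=\Phi^r(A)$, and
\begin{equation}\label{eqnproduct}
(L,\sigma)\cong\prod_{u\in U}u(A)
\end{equation}
as algebras in $\Zc(\B)$. The units $e_u:I\to L$ of the factors span $R\subset L$.

The subobject $R$ is the Hopf subalgebra of matrix coefficients of $\mathsf{Rep}(U)\subset\E$. So, with a suitable indexing of the factors, the coproduct of $e_w$ is $\sum_{uu'=w}e_u\ot e_{u'}$. Let $\E_u$ consist of the comodules on which $e_u$ acts through $\alpha$ as the identity. By Lemma~\ref{lemmacomod}~(ii) and \eqref{eqnproduct}, $\E$ is the direct sum of these non-zero subcategories. The formula for the coproduct makes this a grading by $U$ or its opposite. Since $\E$ is braided, $U$ is abelian.

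The algebra $R$ acts through the counit on $b^0$. It does so on $b^\delta$ as well, since the half braiding of $\Phi(R)$ is trivial. Hence, $\E_0$ lies in the neutral component. By \eqref{eqndim}, it is equal to it.

\emph{The components.} Let $b\in\B$ act on $\E_u$ by $b^\delta$ from the left and by $b^0$ from the right. By Lemma~\ref{lemmacomod}~(ii), this bimodule category is the category of modules in $\B$ over one of the central algebras $w(A)$ in \eqref{eqnproduct}.

Consider the Morita equivalence $\Fun_{\B|\B}(\B,-)$ from $\B$-bimodule categories to $\Zc(\B)$-module categories \cite[Sections~7.12 and~7.13]{EGNO}. It sends $\E_u$ to the category of $w(A)$-modules in $\Zc(\B)$. This is $\B$, with the action of $\Zc(\B)$ twisted by $w^{-1}$.

Every braided autoequivalence of $\Zc(\B)$ is of the form $\Zc(\B)\simeq\Fun_{\B|\B}(\M,\M)\simeq\Zc(\B)$ for an invertible bimodule category $\M$ \cite{ENO,DN13}. For a suitable $\M$, our twisted module category is therefore the category $\Fun_\B(\M,\M)\simeq\B$ of left module endofunctors. But this is also the image under the Morita equivalence of the bimodule category $\M\boxtimes\M^{\mathrm{op}}$ of right exact endofunctors of $\M$. Hence, $\E_u\simeq\M\boxtimes\M^{\mathrm{op}}$, with the two copies of $\B$ acting on one factor each. Both factors are invertible because $\E_u$ is invertible over $\E_0$.
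\end{proof}

\section{Factorization of graded extensions}

We have factorized each component of $\E$. To factorize the tensor product as well, we enlarge the grading group. A \emph{braided $\Gamma$-extension} of a braided finite tensor category is a braided finite tensor category with a faithful $\Gamma$-grading whose neutral component is the given category.

\begin{lemma}\label{lemmafactor}
There are a surjection $\pi:\Gamma=(\mathbb{Z}/N)^r\to U$, braided $\Gamma$-extensions $\Cc'$ of $\B^\rev$ and $\Cc$ of $\B$, and a braided tensor functor
\[
\bigoplus_{g\in\Gamma}\Cc'_g\boxtimes\Cc_g\longrightarrow\E
\]
that equals $\Psi$ in degree zero and is an equivalence from the part of degree $g$ to $\E_{\pi(g)}$.
\end{lemma}

\begin{proof}
We use the following theorem of Davydov-Nikshych \cite{DN21}. Braided $U$-extensions of a braided finite tensor category $\mathcal{A}$ correspond to braided monoidal 2-functors from $U$ to the braided 2-categorical Picard group of $\mathcal{A}$. Equivalently, they correspond to pointed maps from $K(U,2)$ to the double delooping $\mathfrak{X}(\mathcal{A})$ of this Picard group. The homotopy groups of $\mathfrak{X}(\mathcal{A})$ are concentrated in degrees two, three and four. They are the group of invertible braided module categories, the group of invertible transparent objects, and $k^\times$, respectively.

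The Deligne product defines a map
\begin{equation}\label{eqnpic}
\mathfrak{X}(\B^\rev)\times\mathfrak{X}(\B)\longrightarrow\mathfrak{X}(\B^\rev\boxtimes\B)\ ,
\end{equation}
which corresponds to the degreewise product of extensions. It is injective on $\pi_2$, bijective on $\pi_3$, and the multiplication $k^\times\times k^\times\to k^\times$ on $\pi_4$.

The image on $\pi_2$ contains the classes of all $\E_u$. Indeed, the underlying module category is a Deligne product by Proposition~\ref{propgrading}. The module braiding with an object of one tensor factor of $\E_0$ is linear over the other factor. Since the module endomorphisms of an identity functor are scalars here, this braiding acts on one factor only. So the module braiding is a product as well.

Consequently, the only obstruction to lifting the classifying map of $\E$ along \eqref{eqnpic} is a class in $H^5(K(U,2);k^\times)$. This class is natural in $U$. As $H_5(K(U,2))$ is finite, it comes from a class with coefficients in a finite group $\mu_m$ of roots of unity.

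Choose a surjection $\mathbb{Z}^r\to U$. The spaces $K((\mathbb{Z}/N)^r,2)$ form the profinite completion of $K(\mathbb{Z}^r,2)=(\mathbb{CP}^\infty)^r$ \cite{AM}. Therefore,
\[
\varinjlim_NH^5\big(K((\mathbb{Z}/N)^r,2);\mu_m\big)=H^5\big((\mathbb{CP}^\infty)^r;\mu_m\big)=0\ .
\]
The obstruction thus vanishes after pullback to $\Gamma=(\mathbb{Z}/N)^r$ for sufficiently divisible $N$. A lift provides $\Cc'$, $\Cc$, and an equivalence of their degreewise product with the pullback of $\E$ to $\Gamma$.
\end{proof}

\section{Identification of the coend}

We will use three standard properties of a graded extension $\Cc$ of $\B$ \cite{ENO,DN21}:
\begin{itemize}
\item The tensor product induces equivalences $\Cc_g\boxtimes_\B\Cc_h\simeq\Cc_{g+h}$.
\item It identifies $\Cc_{-g}$ with the category of left, and also of right, module functors $\Cc_g\to\B$.
\item The element $\rho_g=\sum_S\FP(S)[P_S]$ has Frobenius-Perron dimension $\FP(\B)$. Here $S$ runs over the simple objects of $\Cc_g$, and $P_S$ is the projective cover.
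\end{itemize}

\begin{proposition}\label{propcoaction}
There is a finite ribbon category $\Cc$, faithfully graded by a finite abelian group with neutral component $\B$, such that $\delta$ extends to a natural monoidal coaction of $L$ on $\Cc$ with the following properties:
\begin{itemize}
\item[(i)] The induced Hopf algebra map $p:\mathbb{F}_\Cc\to L$ is surjective.
\item[(ii)] $W_{y,y'}=c_{y',y}c_{y,y'}$ and $T_y=\theta_y$ for all $y,y'\in\Cc$.
\end{itemize}
\end{proposition}

\begin{proof}
Take $\Cc'$ and $\Cc$ from Lemma~\ref{lemmafactor}. We write $F$ also for the composite tensor functor $\bigoplus_g\Cc'_g\boxtimes\Cc_g\to\E\to\B$, and $m$ for its monoidal structure.

\emph{Step 1: The functor $F$ is a tensor product.} For $x\in\Cc'_g$, the functor $F(x\boxtimes-):\Cc_g\to\B$ is a right module functor. Therefore,
\[
F(x\boxtimes y)=Gx\ot y
\]
for an exact left $\B$-module functor $G:\Cc'_g\to\Cc_{-g}$. Under this identification, $m_{x\boxtimes y,I\boxtimes b}$ is the identity for $b\in\B$. In degree zero, $G$ is the identity functor. Since $F$ is a tensor functor, $G$ preserves Frobenius-Perron dimensions.

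We claim that $G$ is an equivalence. Its left adjoint $G^l$ is a module functor between indecomposable exact module categories. By the Frobenius-Perron theorem, it multiplies dimensions by a constant. It also preserves projectives, and
\[
\dim\mathrm{Hom}(G^l\rho_{-g},x)=\FP(Gx)=\FP(x)\ .
\]
So $G^l$ sends $\rho_{-g}$ to the corresponding element for $\Cc'_g$, and the constant is one. Both functors are faithful, so the unit of the adjunction is a monomorphism and the counit is an epimorphism. By comparing dimensions, both are isomorphisms.

\emph{Step 2: The coaction.} The comodule structure $Gx\ot y\to Gx\ot y\ot L$ is natural in $x$ and $y$. It is left $\B$-linear in $x$, since $\B^\rev$ is sent to trivial comodules. By Step~1, it is a morphism of left module functors $\Cc_{-g}\to\B$. Hence, it equals $\id\ot\delta_y$ for a unique natural coaction $\delta_y:y\to y\ot L$. In degree zero, this is the given coaction.

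\emph{Step 3: Monoidality.} The functor to $\E$ is braided, and $\sigma_{b^\delta,Y}=c_{b,Y}$. For $b\in\B$, this gives us $(\id\ot c_{b,y})\,m_{I\boxtimes b,x\boxtimes y}=c_{b,Gx\ot y}$, i.e.
\begin{equation}\label{eqnm}
m_{I\boxtimes b,x\boxtimes y}=c_{b,Gx}\ot\id_y\ .
\end{equation}
Consider the isomorphism
\[
\kappa=m_{x\boxtimes y,x'\boxtimes y'}\,(\id\ot c_{y,Gx'}\ot\id)^{-1}:Gx\ot Gx'\ot y\ot y'\longrightarrow G(x\ot x')\ot y\ot y'\ .
\]
By the associativity of $m$ and \eqref{eqnm}, it is $\B$-balanced between $y$ and $y'$ and right $\B$-linear in $y'$. Thus $\kappa=\gamma\ot\id_{y\ot y'}$ for an isomorphism $\gamma:Gx\ot Gx'\to G(x\ot x')$.

The braiding $c_{y,Gx'}$ carries the coaction on the tensor product of our two comodules to the tensor product coaction on the factor $y\ot y'$. Since $m$ is colinear, the latter coaction equals $\delta_{y\ot y'}$. So $\delta$ is monoidal and defines a Hopf algebra map $p:\mathbb{F}_\Cc\to L$.

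Each object of $\E$ is a quotient of a sum of comodules $Gx\ot y$, so its coaction factors through the image of $p$. Applying this to the regular comodule proves (i).

\emph{Step 4: Braiding and twist.} Compatibility with the braiding $\sigma_{Y,b}$ for $Y=Gx\ot y$ reads
\[
m_{I\boxtimes b,x\boxtimes y}\,c_{b,Gx\ot y}^{-1}\,(\id\ot W_{y,b})=\id\ot c_{y,b}\ .
\]
By \eqref{eqnm}, this says $W_{y,b}=c_{b,y}c_{y,b}$ for $b\in\B$.

For arbitrary $y,y'\in\Cc$, put $\beta_{y,y'}=(c_{y',y}c_{y,y'})^{-1}W_{y,y'}$. The double braiding is a monoidal structure on $\id_\Cc$ that commutes with the braiding. By \eqref{eqntwist}, the same holds for $W$, and hence for $\beta$. Since $\beta_{y,b}=\id$, we also have $\beta_{b,y}=\id$.

The cocycle identity for $\beta$, with one of its three arguments in $\B$, now shows that $\beta$ is balanced and $\B$-linear on both sides. Therefore, $\beta$ is a scalar $\beta(g,h)$ on $\Cc_g\times\Cc_h$. It is symmetric. It is a bicharacter because both $W$ and the double braiding satisfy \eqref{eqnWmult}.

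Pull back $\Cc$, with its coaction, along $(\mathbb{Z}/2N)^r\to(\mathbb{Z}/N)^r$. On the larger group, there is a bicharacter $\beta'$ with $\beta'(g,h)\beta'(h,g)=\beta(g,h)$. On the standard generators $g_i$, we can take for $\beta'(g_i,g_j)$ the value $\beta(g_i,g_j)$ if $i<j$, a square root of it if $i=j$, and $1$ if $i>j$.

Multiply the braiding of $\Cc$ by $\beta'$. This does not change braidings with $L$, which has degree zero. So it changes neither the tensor product of coactions nor $W$. Now $W$ is the double braiding, and $T$ is a twist by \eqref{eqntwist}. This twist is compatible with duals because $v$ is invariant under the antipode. We take it as the ribbon structure, which extends that of $\B$.
\end{proof}

\begin{theorem}[Reconstruction]\label{thmmain}
Let $Z$ be a regular non-compact theory. Then there are
\begin{itemize}
\item a finite ribbon category $\Cc$ that is modular up to sign, with reduced coend $L$,
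\item a braided monoidal functor $J:\Cob\to\Cc$ that sends $H$, with its Hopf structure, pairing and ribbon form, to $L$, with its canonical Hopf structure, pairing and ribbon form,
\item and injective linear maps $Z_n\to\Cc(I,L^{\ot n})$.
\end{itemize}
These maps intertwine $\star$ with $\ot$, and the action of each cobordism $N$ with composition with $J(N)$. Their images contain all morphisms that factor through a projective object.
\end{theorem}

\begin{proof}
Choose $\Cc$ as in Proposition~\ref{propcoaction}, with grading group $\Gamma$ of minimal order. By (ii), the surjection $p$ pulls back $\omega$ and $v$ to the canonical pairing and ribbon form of $\mathbb{F}_\Cc$. Since $\omega$ is non-degenerate, the kernel of $p$ is the radical of that pairing. Thus $L$ is the reduced coend of $\Cc$.

By (i), (ii) and non-degeneracy, an object $y$ is transparent if and only if $\delta_y$ is trivial. In that case, $\theta_y=\id$. Let $y\neq0$ be transparent and homogeneous, and let $s\subset y$ be simple. By Lemma~\ref{lemmatrivial}, both $s\ot s^\vee$ and $y\ot s^\vee$ are sums of copies of $I$. Hence, $s$ is invertible and $y$ is a sum of copies of $s$. The same lemma shows that the degree embeds the group $K$ of invertible transparent objects into $\Gamma$.

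The self-braiding is a homomorphism $K\to\{\pm1\}$. Its kernel $K_0$ spans a transparent Tannakian subcategory with trivial twist. The de-equivariantization of $\Cc$ by this subcategory is a finite ribbon category, graded by $\Gamma/K_0$, with neutral component $\B$. The coaction descends to it, because it is trivial on the algebra $\bigoplus_{s\in K_0}s$. Properties (i) and (ii) are preserved. By minimality, $K_0$ is trivial.

So $K$ is trivial, or it is generated by one odd line with trivial twist. That line has non-zero degree, whereas $\mathbb{F}_\Cc$ has degree zero. Therefore, $\Cc$ is modular up to sign.

Define $J$ as the composite $\Cob\to\D\to\B\subset\Cc$. The maps $Z_n=\D(I,L^{\ot n})\to\Cc(I,L^{\ot n})$ have the asserted properties by Lemma~\ref{lemmaD} and Theorem~\ref{thmfinite}. For the last assertion, note that the degree zero part of a projective object of $\Cc$ lies in $\Pp$.
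\end{proof}

\begin{remark}\label{remdetermined}
By drilling out arcs that connect boundary components, we can write each connected bordism in $\Bord^{\mathrm{nc}}$ as a composite of three parts: a ball or an iterated product, then the closure of a morphism of $\Cob$, and then an iterated coproduct. The composite $\star\circ\nabla$ is given by the morphism $\Omega\ot\id$ of $\Cob$. Moreover, the map $\Cc(I,Y)\ot_k\Cc(I,Y')\to\Cc(I,Y\ot Y')$ is injective. Hence, $J$ and the subspaces $Z_n\subset\Cc(I,L^{\ot n})$ determine $\nabla$, and with it the entire theory.
\end{remark}

\section{Consequences and examples}

\begin{corollary}\label{corconsequences}
Let $Z$ be a regular non-compact theory, and let $\Cc$ be as in Theorem~\ref{thmmain}.
\begin{itemize}
\item[(i)] All state spaces are finite-dimensional, and $Z_0=k$.
\item[(ii)] For a closed connected three-manifold, the value of $Z$ on the complement of a ball is its Lyubashenko invariant for $\Cc$, with the normalization given by $J$.
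\item[(iii)] Every Dehn twist acts by a scalar multiple of a quasi-unipotent operator.
\item[(iv)] The invariant of $\mathbb{S}^2\times\mathbb{S}^1$ is non-zero if and only if $\Cc$ is semisimple. In this case, $Z_n=\Cc(I,L^{\ot n})$.
\end{itemize}
\end{corollary}

\begin{proof}
Statements (i) and (ii) are immediate from the theorem. Up to conjugation and weight, $J$ sends a Dehn twist to an automorphism induced by the twist of $\Cc$. The latter is quasi-unipotent by \cite{Eti}, which proves (iii).

The invariant in (iv) is $\Omega_I$, up to a non-zero scalar. If it is non-zero, then $I\in\Pp$, so $I$ is projective and $\Cc$ is semisimple. If $I$ is projective, then $\Omega_I\neq0$ by Lemma~\ref{lemmatrace}~(iii). In the semisimple case, every morphism factors through a projective object.
\end{proof}

Part (iv) applies to any theory that is defined on all of $\Bord$ and has a one-dimensional state space on the sphere. Indeed, $Z_0$ is then a Frobenius algebra, so $\nabla$ is non-zero on it. By naturality, $\nabla(a\star b)$ is a fixed non-zero multiple of $a\ot b$, so the theory is regular.

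\begin{example}\label{exconverse}
Let $\Cc$ be a modular category. The theory of \cite{DGGPR}, restricted to uncolored bordisms and dualized to match our convention, is a non-compact theory with state spaces $\Cc(I,\mathbb{F}^{\ot n})$. Its product is the monoidal product, so (R1) holds by \cite[Proposition~11.6]{Woi}.

The object $\mathbb{F}$ generates the adjoint subcategory, which contains the projective cover $P_I$ of the unit. Being projective and injective, $P_I$ is a summand of some $\mathbb{F}^{\ot n}$. Modularity implies $\Omega_{P_I}\neq0$ \cite[Section~2]{DGGPR}. Therefore, (R2) holds as well.
\end{example}

\begin{remark}\label{remhypotheses}
Direct sums of regular theories satisfy (R2) and have $\dim Z_0>1$, so (R1) cannot be omitted.

To see that (R2) is needed, start from a regular theory with non-semisimple $\Cc$ and divide $\D$ by its negligible morphisms. These include the proper tensor ideal $\mathcal{J}$. Hence, the quotient spaces form a non-compact theory with $\nabla=0$. It satisfies (R1), because each non-zero morphism out of $I$ now has a left inverse. As $\nabla$ vanishes, we may tensor the state space of each connected surface with the polynomial algebra $k[x]$. The result satisfies (R1) and has infinite-dimensional state spaces.
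\end{remark}

\small
\begin{thebibliography}{DGGPR}

\bibitem[AM]{AM} M.~Artin, B.~Mazur. \emph{Etale Homotopy}. Lecture Notes in Math.~100, Springer, 1969.

\bibitem[And]{And} A.~Andreev. Homological topological quantum field theories. arXiv:2607.09601, 2026.

\bibitem[BDSV]{BDSV} B.~Bartlett, C.~L.~Douglas, C.~Schommer-Pries, J.~Vicary. Modular categories as representations of the 3-dimensional bordism 2-category. arXiv:1509.06811, 2015.

\bibitem[BEO]{BEO} D.~Benson, P.~Etingof, V.~Ostrik. New incompressible symmetric tensor categories in positive characteristic. \emph{Duke Math.~J.} 172, 2023.

\bibitem[BP]{BP} I.~Bobtcheva, R.~Piergallini. On 4-dimensional 2-handlebodies and 3-manifolds. \emph{J.~Knot Theory Ramifications} 21, 2012.

\bibitem[CGPV]{CGPV} F.~Costantino, N.~Geer, B.~Patureau-Mirand, A.~Virelizier. Non compact (2+1)-TQFTs from non-semisimple spherical categories. arXiv:2302.04509, 2023.

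\bibitem[Cou]{Cou} K.~Coulembier. Monoidal abelian envelopes. \emph{Compos. Math.} 157, 2021.

\bibitem[CY]{CY} L.~Crane, D.~Yetter. On algebraic structures implicit in topological quantum field theories. \emph{J.~Knot Theory Ramifications} 8, 1999.

\bibitem[DGGPR]{DGGPR} M.~De~Renzi, A.~M.~Gainutdinov, N.~Geer, B.~Patureau-Mirand, I.~Runkel. 3-dimensional TQFTs from non-semisimple modular categories. \emph{Selecta Math.} 28, 2022.

\bibitem[DGNO]{DGNO} V.~Drinfeld, S.~Gelaki, D.~Nikshych, V.~Ostrik. On braided fusion categories~I. \emph{Selecta Math.} 16, 2010.

\bibitem[DN13]{DN13} A.~Davydov, D.~Nikshych. The Picard crossed module of a braided tensor category. \emph{Algebra Number Theory} 7, 2013.

\bibitem[DN21]{DN21} A.~Davydov, D.~Nikshych. Braided Picard groups and graded extensions of braided tensor categories. \emph{Selecta Math.} 27, 2021.

\bibitem[EGNO]{EGNO} P.~Etingof, S.~Gelaki, D.~Nikshych, V.~Ostrik. \emph{Tensor Categories}. Math. Surveys Monogr.~205, Amer. Math. Soc., 2015.

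\bibitem[ENO]{ENO} P.~Etingof, D.~Nikshych, V.~Ostrik. Fusion categories and homotopy theory. \emph{Quantum Topol.} 1, 2010.

\bibitem[EP]{EP} P.~Etingof, D.~Penneys. Rigidity of non-negligible objects of moderate growth in semisimple braided categories. arXiv:2412.17681, 2024.

\bibitem[Eti]{Eti} P.~Etingof. On Vafa's theorem for tensor categories. \emph{Math. Res. Lett.} 9, 2002.

\bibitem[GKP]{GKP} N.~Geer, J.~Kujawa, B.~Patureau-Mirand. Generalized trace and modified dimension functions on ribbon categories. \emph{Selecta Math.} 17, 2011.

\bibitem[Hab]{Hab} K.~Habiro. Bottom tangles and universal invariants. \emph{Algebr. Geom. Topol.} 6, 2006.

\bibitem[Juh]{Juh} A.~Juh\'asz. Defining and classifying TQFTs via surgery. \emph{Quantum Topol.} 9, 2018.

\bibitem[Ker]{Ker} T.~Kerler. Towards an algebraic characterization of 3-dimensional cobordisms. In \emph{Diagrammatic Morphisms and Applications}, Contemp. Math.~318, 2003.

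\bibitem[KL]{KL} T.~Kerler, V.~V.~Lyubashenko. \emph{Non-Semisimple Topological Quantum Field Theories for 3-Manifolds with Corners}. Lecture Notes in Math.~1765, Springer, 2001.

\bibitem[Lyu]{Lyu} V.~V.~Lyubashenko. Invariants of 3-manifolds and projective representations of mapping class groups via quantum groups at roots of unity. \emph{Comm. Math. Phys.} 172, 1995.

\bibitem[MW]{MW} L.~M\"uller, L.~Woike. Modular functors with singularities from vertex operator algebras beyond rigidity and finiteness. arXiv:2608.28579, 2026.

\bibitem[Shi]{Shi} K.~Shimizu. Non-degeneracy conditions for braided finite tensor categories. \emph{Adv. Math.} 355, 2019.

\bibitem[Tur]{Tur} V.~G.~Turaev. \emph{Quantum Invariants of Knots and 3-Manifolds}. De Gruyter, 1994.

\bibitem[Woi]{Woi} L.~Woike. The cyclic and modular microcosm principle in quantum topology. arXiv preprint, 2024.

\bibitem[Yer]{Yer} D.~Yeral. Open modular functors from non-finite tensor categories. arXiv:2602.03519, 2026.

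\end{thebibliography}

\end{document}
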